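\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sE}{\mathsf E}
\newcommand{\sN}{\mathsf N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\Rz}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}

\title[Wave systems with antisymmetric potential, $d\ge 3$]{Wave systems with antisymmetric potential in dimension $d\ge3$ and critical well-posedness for half-wave maps}
\author{Claude}
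\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish scale-invariant a priori bounds for systems
$\pa_{tt}u-\Delta u=\Omega\cdot du+F$ with antisymmetric potential $\Omega$ in every dimension $d\ge3$. Such bounds were known for $d\ge4$. As a consequence, half-wave maps from $\R^3$ to $\Sph^2$ with data small in $\dot H^{3/2}$ exist globally, depend continuously on the data, and scatter. No angular regularity, weighted decay or Besov summability is needed. The main tool is a substitute for the false three-dimensional $L^2_tL^\infty_x$ Strichartz estimate that does not rely on null structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rivi\`ere \cite{Riv} discovered that the planar elliptic system $\Delta u=\Omega\cdot\nabla u$ has a regularity theory when $\Omega\in L^2$ is antisymmetric, because a change of gauge removes the critical part of $\Omega$. Reyes Farina and Schikorra \cite{RS} carried this idea over to the hyperbolic system
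\begin{equation}\label{eq:wave}
\pa_{tt}u-\Delta u=\Omega\cdot du+F\qquad\text{in }\R^d\times[0,T].
\end{equation}
Here $u$ takes values in $\R^N$, the matrices $\Omega_0,\dots,\Omega_d$ are antisymmetric, and
\[
\Omega\cdot du:=\Omega_0\pa_tu-\sum_{a=1}^d\Omega_a\pa_au .
\]
They obtained a priori bounds at the critical regularity for $d\ge4$. The restriction comes from Strichartz estimates that are $L^2$ in time. For $d=3$ there is no such estimate: even the $L^2_tL^\infty_x$ bound fails \cite{KM,MS}.

We show that the a priori bounds nevertheless hold for $d=3$. The proof works in all dimensions $d\geq 3$. Throughout, $\nu:=\frac{d-2}2$.

\begin{theorem}\label{th:main}
Let $d\ge3$ and $K\ge1$. There are $\eps,C>0$, depending only on $d,N,K$, with the following property. Let $u$ be a regular map solving \eqref{eq:wave}, let $(\Omega,F)$ be $K$-admissible in the sense of Definition~\ref{def:adm}, and assume
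\[
\|du(0)\|_{\dot H^\nu}\le\eps .
\]
Then
\begin{equation}\label{eq:main}
\|du\|_{L^\infty_t\dot H^\nu_x}+\big\||\nabla|^{\frac{d-3}4}du\big\|_{L^4_{t,x}}\le C\|du(0)\|_{\dot H^\nu}.
\end{equation}
More precisely, in the norms of Definition~\ref{def:norms},
\begin{equation}\label{eq:mainw}
\|du\|_{\cS_\om}\le C\|du(0)\|_{\cH_\om}\qquad\text{for every weight }\om.
\end{equation}
\end{theorem}

``Regular'' is a qualitative smoothness condition, defined at the end of this section. Only the data are assumed small, whereas \cite[Theorem 1.1]{RS} also assumes smallness of the solution at all times. Our admissibility conditions have the same meaning as those of \cite{RS}, but they are expressed in other norms. So for $d\ge4$ neither abstract theorem formally contains the other. Both apply to wave maps and to the half-wave map equation
\begin{equation}\label{eq:hwm}
\pa_tu=u\wedge\Lambda u,\qquad u(0)=u_0,\qquad \Lambda:=(-\Delta)^{1/2},
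\end{equation}
for $u:\R^d\times\R\to\Sph^2$. For the latter we obtain the following result.

\begin{corollary}[Global well-posedness for half-wave maps]\label{co:hwm}
Let $d\ge3$. There is $\eps>0$ such that the following holds. Let $q\in\Sph^2$ and $u_0:\R^d\to\Sph^2$ satisfy
\[
u_0-q\in H^{d/2}(\R^d),\qquad\|u_0\|_{\dot H^{d/2}}<\eps .
\]
Then \eqref{eq:hwm} has a solution with $u-q\in C(\R;H^{d/2})$ and these properties.
\begin{enumerate}
\item[(a)] $\|du\|_{L^\infty(\R;\dot H^\nu)}+\||\nabla|^{\frac{d-3}4}du\|_{L^4(\R^d\times\R)}\lesssim\|u_0\|_{\dot H^{d/2}}$.
\item[(b)] The Littlewood--Paley pieces $u_k$ satisfy
\begin{equation}\label{eq:class}
\sum_{k\ge1}\frac{2^k}{k}\|u_k\|_{L^2((-T,T);L^\infty)}^2<\infty\qquad\text{for all }T>0,
\end{equation}
and $u$ is the only $\Sph^2$-valued solution with $u-q\in L^\infty_{loc}(\R;H^1)$ and \eqref{eq:class}.
\item[(c)] The map $u_0-q\mapsto u-q$ is continuous from $H^{d/2}$ to $C([-T,T];H^{d/2})$ for every $T$. If $u_0-q\in H^\infty$, then $u$ is smooth.
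\item[(d)] There are $f_\pm\in\dot H^\nu$ with $\|(\pa_t+i\Lambda)u(t)-e^{it\Lambda}f_\pm\|_{\dot H^\nu}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{corollary}

Small data global regularity for \eqref{eq:hwm} was proved in the Besov space $\dot B^{d/2}_{2,1}$ by Krieger and Sire \cite{KS} for $d\ge5$, and by Kiesenhofer and Krieger \cite{KK} for $d=4$. The Sobolev space $\dot H^{d/2}$ was reached by Liu \cite{Liu} for $d\ge5$ and in \cite{RS} for $d\ge4$. Uniqueness under an $L^2_t$ Lorentz bound is due to \cite{ERS}. Krieger and Sire pointed out that lower dimensions are difficult because the nonlocal terms appear to lack the null structure of wave maps.

For $d=3$ the best previous result we know is that of Marsden \cite{Mar}. It requires smooth data, constant outside a compact set, such that $u_0$, the functions $x_a\pa_bu_0$, and the angular derivatives of all of these are small in $\dot B^{3/2}_{2,1}$. Corollary~\ref{co:hwm} replaces these conditions by smallness of $\|u_0\|_{\dot H^{3/2}}$. For $d=1$ the equation is integrable; see \cite{GL,TT} for recent results. We do not treat $d=2$. For wave maps, small data global regularity is known \cite{Tao2,Kri,Tat}, and we claim no new result for them.

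The new ingredient is Proposition~\ref{pr:key}. The $L^2_tL^\infty_x$ norm of $g$ is the best constant in $\|gw\|_{L^2_{t,x}}\le C\|w\|_{L^\infty_tL^2_x}$. We test instead only against functions $w$ made of $L$ pieces of free waves, and allow a factor $\sqrt{1+\log L}$. The resulting norm is finite for frequency-localized free waves in $\R^3$. It depends only on $|g|$ and is translation invariant. It therefore works with gauge transformations and nonlocal operators just as $L^2_tL^\infty_x$ does.

Several other ideas are borrowed. Piecewise free waves are the atoms of the $U^p$ spaces of \cite{KT,HHK}, and bilinear estimates for such atoms were developed in \cite{Can} and applied to wave maps in \cite{CH}. We use the bilinear estimate of Klainerman and Machedon \cite{KM,FK}, a Rademacher--Menshov splitting, and the Christ--Kiselev decomposition \cite{CK}. The gauge is Tao's \cite{Tao1,Tao2}, in the exactly orthogonal form of \cite{Tat,ST}, and our weights play the role of Tao's frequency envelopes. The div-curl system for the gauged derivative follows \cite{SS,NSU,RS}. The wave form of \eqref{eq:hwm} is from \cite{KS}, and the uniqueness proof is of Yudovich type.

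\medskip\noindent\textbf{Outline.}
Section~\ref{s:adm} introduces the norms and the conditions on $\Omega$ and $F$. The gauge is built in Section~\ref{s:gauge}, and Theorem~\ref{th:main} is proved in Section~\ref{s:apriori}. Section~\ref{s:examples} checks admissibility for wave maps and half-wave maps, and Section~\ref{s:wp} proves Corollary~\ref{co:hwm}. Appendices~\ref{s:prod} and~\ref{s:strich} contain the product estimates and the linear estimates. They use only Section~\ref{s:adm}.

\medskip\noindent\textbf{Notation.}
We write $\pa_0=\pa_t$ and $du=(\pa_0u,\dots,\pa_du)$. The indices $\alpha,\beta$ run from $0$ to $d$. We set $\tau_hf=f(\cdot+h)$ and $\delta_hf=\tau_hf-f$ for $h\in\R^d$.

Fix a radial $\varphi\in C_c^\infty(\{|\xi|<2\})$ with $0\le\varphi\le1$ and $\varphi=1$ on $\{|\xi|\le1\}$. Put $f_{\le k}=\varphi(2^{-k}D)f$ and $f_k=\Delta_kf=f_{\le k}-f_{\le k-1}$ for $k\in\Z$. These operators act in $x$.

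On a compact interval $I$, a function is \emph{regular} if it lies in $C^l(I;H^l(\R^d))$ for all $l$. A \emph{regular map} is a constant plus a regular function. For regular functions $f=\sum_kf_k$, and $\sum_k\|\pa^\gamma f_k\|_{L^\infty}<\infty$ for every space-time derivative $\pa^\gamma$. This justifies the rearrangements of dyadic sums below. Unless stated otherwise, implicit constants do not depend on the time interval or the weight.

\section{Function spaces and conditions on $\Omega$ and $F$}\label{s:adm}

We first define substitutes $\sW,\sE,\sN$ for $L^2_tL^\infty_x$, $L^\infty_tL^2_x$ and $L^1_tL^2_x$.

\begin{definition}
An \emph{$L$-step wave} is a function $w=\sum_{n=1}^L1_{I_n}(t)e^{it\Lambda}f^{n}$, where the $I_n$ are disjoint intervals and $\|f^n\|_{L^2}\le1$. For measurable functions on $\R^d\times\R$ set
\begin{gather*}
\|g\|_\sW=\sup_{L\ge1}\ \sup_{w\ L\text{-step wave}}\frac{\|gw\|_{L^2_{t,x}}}{\sqrt{1+\log L}},\\
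\|h\|_\sE=\sup_{\|g\|_\sW\le1}\|gh\|_{L^2_{t,x}},\qquad
\|F\|_\sN=\sup_{\|h\|_\sE\le1}\iint|F||h|\,dx\,dt .
\end{gather*}
Functions on $\R^d\times I$ are extended by zero.
\end{definition}

Each of these norms is a supremum of weighted Lebesgue norms. So it is monotone in the absolute value, and it satisfies Minkowski's integral inequality and Fatou's lemma. Each is also invariant under spatial translations. Hence convolution with an $L^1(\R^d)$ kernel is bounded. In particular, if $X\in\{\sW,\sE,\sN\}$ and $f$ has frequencies $|\xi|\lesssim2^k$, then $\|\nabla^lf\|_X\lesssim2^{lk}\|f\|_X$. Moreover $\|\nabla f_k\|_X\approx 2^k\|f_k\|_X$, and Riesz transforms are bounded on each dyadic piece.

The definitions give
\begin{gather}
\|g\|_\sW\le\|g\|_{L^2_tL^\infty_x},\qquad\|h\|_{L^\infty_tL^2_x}\le\|h\|_\sE,\qquad\|F\|_\sN\le\|F\|_{L^1_tL^2_x},\label{eq:emb}\\
\|gh\|_{L^2_{t,x}}\le\|g\|_\sW\|h\|_\sE,\qquad\|g\tilde gh\|_\sN\le\|g\|_\sW\|\tilde g\|_\sW\|h\|_\sE,\label{eq:holder}\\
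\|w\|_\sE\le\sqrt{1+\log L}\quad\text{for every $L$-step wave }w.\label{eq:step}
\end{gather}
For the second inequality in \eqref{eq:emb}, test with $g=g(t)$. For the second in \eqref{eq:holder}, use Cauchy--Schwarz.

\begin{definition}\label{def:norms}
A \emph{weight} is a positive sequence $(\om_k)_{k\in\Z}$ with $\om_k\le\om_{k+1}\le4\om_k$. Put
\[
[f]_k=2^{k\nu}\|f_k\|_\sE+2^{-k/2}\|f_k\|_\sW
\]
and
\begin{gather*}
\|f\|_{\cS_\om}=\big\|\om_k[f]_k\big\|_{\ell^2},\qquad
\|F\|_{\cN_\om}=\big\|\om_k2^{k\nu}\|F_k\|_\sN\big\|_{\ell^2},\\
\|f\|_{\cH_\om}=\big\|\om_k2^{k\nu}\|f_k\|_{L^2_x}\big\|_{\ell^2}.
\end{gather*}
We omit $\om$ when $\om\equiv1$.
\end{definition}

For $\om_k=2^{\sigma k}$ with $0\le\sigma\le2$, the $\cH_\om$ norm is equivalent to the $\dot H^{\nu+\sigma}$ norm. By \eqref{eq:holder}, $\|f_k\|_{L^4_{t,x}}^2\le2^{-k(d-3)/2}[f]_k^2$. With \eqref{eq:emb} and the Littlewood--Paley inequality, this gives
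\begin{equation}\label{eq:Sctrl}
\|f\|_{L^\infty_t\cH_\om}\le\|f\|_{\cS_\om},\qquad\big\||\nabla|^{\frac{d-3}4}f\big\|_{L^4_{t,x}}\lesssim\|f\|_\cS .
\end{equation}
Let $[f]^*_k=\sum_{j\le k}2^{(j-k)/2}[f]_j$. For regular $f$, Bernstein's and Young's inequalities give
\begin{equation}\label{eq:low}
\|f_{\le k}\|_{L^\infty}\lesssim2^k\|f\|_\cS,\qquad\|f_{\le k}\|_\sW\le2^{k/2}[f]_k^*,\qquad\|[f]^*\|_{\ell^2}\lesssim\|f\|_\cS .
\end{equation}
For a bounded function $b$ we have
\begin{equation}\label{eq:b}
\|b_k\|_{L^\infty}+2^{kd/2}\|b_k\|_\sE+2^{k/2}\|b_k\|_\sW\approx[\nabla b]_k .
\end{equation}

\begin{definition}[Admissible $\Omega$ and $F$]\label{def:adm}
Let $u$ be a regular map on $[0,T]$, let $\Omega$ and $F$ be regular, and put
\[
G_{\alpha\beta}=\Omega_\alpha\pa_\beta u-\Omega_\beta\pa_\alpha u .
\]
The pair $(\Omega,F)$ is \emph{$K$-admissible} if $\Omega_\alpha=\pa_\alpha B+R_\alpha$ for a regular $so(N)$-valued function $B$ with the following property. On every interval $[0,T']\subset[0,T]$ on which $\|du\|_\cS\le1$, for every weight and all $\alpha,\beta$,
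\begin{align}
\|dB\|_{\cS_\om}&\le K\|du\|_{\cS_\om},\label{eq:A1}\\
\|R_\alpha\pa_\beta u\|_{\cN_\om}+\|G_{\alpha\beta}\|_{\cN_\om}+\|F\|_{\cN_\om}&\le K\|du\|_\cS\|du\|_{\cS_\om}.\label{eq:A2}
\end{align}
\end{definition}

Condition \eqref{eq:A1} is a growth condition. The bound on $R$ says that $\Omega$ is a gradient up to a perturbation, which is an integrated form of the curl condition of \cite{RS}. The bound on $G$ corresponds to their cancellation condition. Proposition~\ref{pr:Omega} shows that the conditions on $B$ and $R$ hold for every potential of the form $a(u)\,du$.

\section{Estimates for the gauge}\label{s:gauge}

The Coulomb gauge involves Riesz transforms that are not frequency localized, and we have no bounds for these on $\sW$, $\sE$ or $\sN$. We therefore remove $dB$ one frequency at a time.

\begin{proposition}\label{pr:gauge}
Let $B$ be regular and $so(N)$-valued, with $\|dB\|_\cS\le K$. There is a smooth $SO(N)$-valued function $P$, with bounded derivatives of all orders, such that $|P-\Id|\lesssim\sum_k|B_k|$ and
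\begin{equation}\label{eq:P}
\|\nabla P\|_{\cS_\om}\lesssim_K\|dB\|_{\cS_\om}.
\end{equation}
Moreover $A_\alpha:=\pa_\alpha P\,P^T+P\,\pa_\alpha B\,P^T$ satisfies, for all regular $f$,
\begin{equation}\label{eq:A}
\|A_\alpha f\|_{\cN_\om}\lesssim_K\|dB\|_\cS\big(\|dB\|_\cS\|f\|_{\cS_\om}+\|dB\|_{\cS_\om}\|f\|_\cS\big).
\end{equation}
\end{proposition}

\begin{proof}
For $\lambda=k-1+\theta$ with $k\in\Z$ and $0\le\theta<1$, put
\[
B^\lambda=(1-\theta)B_{\le k-1}+\theta B_{\le k},\qquad\dot B^\lambda=\pa_\lambda B^\lambda=B_k .
\]
The function $\lambda\mapsto\dot B^\lambda$ is integrable over $\R$ with values in $C^l_b(\R^d\times I)$, for each $l$. So
\[
\pa_\lambda U^\lambda=-U^\lambda\dot B^\lambda,\qquad U^{-\infty}=\Id
\]
has a unique solution, and $P:=U^{+\infty}$ exists in each $C^l_b$. Antisymmetry gives $U^\lambda\in SO(N)$. Dropping the superscript $\lambda$ on $U$, we compute
\begin{align}
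\pa_\lambda(\pa_\alpha U\,U^T)&=-U\,\pa_\alpha\dot B^\lambda\,U^T,\label{eq:U1}\\
\pa_\lambda(U\,\pa_\alpha B^\lambda\,U^T)&=U\big(\pa_\alpha\dot B^\lambda+[\pa_\alpha B^\lambda,\dot B^\lambda]\big)U^T.\label{eq:U2}
\end{align}
By \eqref{eq:U1},
\[
\nabla U^\lambda=-\Big(\int_{-\infty}^\lambda U^s\,\nabla\dot B^s\,(U^s)^T\,ds\Big)U^\lambda .
\]
By \eqref{eq:b}, $\|\nabla^l\dot B^s\|_{L^\infty}\lesssim K2^{ls}$. Induction on $l$ therefore gives
\begin{equation}\label{eq:Ul}
\|\nabla^lU^\lambda\|_{L^\infty}\lesssim_{K,l}2^{l\lambda}.
\end{equation}

Now
\[
P=\Id-\sum_k\Big(\int_{k-1}^kU^\lambda\,d\lambda\Big)B_k ,
\]
which proves the pointwise bound. By \eqref{eq:Ul}, the $l$-th derivatives of the $k$-th term are $\lesssim2^{lk}\|B_k\|_X$ in $X\in\{\sE,\sW\}$. Lemma~\ref{la:sum} with $(X,\sigma)=(\sE,\frac d2)$ and $(\sW,\frac12)$ yields \eqref{eq:P}.

Adding \eqref{eq:U1} and \eqref{eq:U2} and integrating in $\lambda$, we find
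\[
A_\alpha=\int_0^1\sum_kU^{k-1+\theta}\big[(1-\theta)\pa_\alpha B_{\le k-1}+\theta\,\pa_\alpha B_{\le k},\,B_k\big](U^{k-1+\theta})^T\,d\theta .
\]
For fixed $\theta$, each entry of $A_\alpha f$ is a finite sum of expressions covered by Lemma~\ref{la:tri}, with $b$ an entry of $B$ and $g$ an entry of $\pa_\alpha B$. This proves \eqref{eq:A}.
\end{proof}

\section{A priori bounds: Proof of Theorem~\ref{th:main}}\label{s:apriori}

We begin with a linear estimate for space-time div-curl systems. Let $\Rz_a=\pa_a\Lambda^{-1}$.

\begin{lemma}\label{la:divcurl}
Let $\Psi_0,\dots,\Psi_d$ be regular and $\R^N$-valued on $[0,T]$, and put
\[
Z=\pa_t\Psi_0-\sum_{a=1}^d\pa_a\Psi_a,\qquad Z_{\alpha\beta}=\pa_\alpha\Psi_\beta-\pa_\beta\Psi_\alpha .
\]
Then $\|\Psi\|_{\cS_\om}\lesssim\|\Psi(0)\|_{\cH_\om}+\|Z\|_{\cN_\om}+\sum_{\alpha,\beta}\|Z_{\alpha\beta}\|_{\cN_\om}$.
\end{lemma}

\begin{proof}
Let $\Theta=\sum_b\Rz_b\Psi_b$ and $\Xi_a=\Psi_a+\Rz_a\Theta$, where $a,b$ run from $1$ to $d$. Since $\sum_b\Rz_b\pa_b=-\Lambda$,
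\begin{gather}
(\pa_t-i\Lambda)(\Psi_0-i\Theta)=Z-i\sum_b\Rz_bZ_{0b},\label{eq:phi}\\
\pa_t\Xi_a=Z_{0a}+\Rz_a\sum_b\Rz_bZ_{0b},\qquad\Lambda\Xi_a=\sum_b\Rz_bZ_{ab}.\notag
\end{gather}
Apply Proposition~\ref{pr:lin} to $\Psi_0-i\Theta$ and to each $\Xi_a$. The functions $\Psi_0$ and $\Theta$ are real, and $\Psi_a=\Xi_a-\Rz_a\Theta$. The claim follows.
\end{proof}

\begin{lemma}\label{la:boot}
Let $u$ be a regular map solving \eqref{eq:wave}, with $(\Omega,F)$ $K$-admissible. There is $C_0=C_0(d,N,K)$ such that, on every interval $[0,T']$ on which $\|du\|_\cS\le1$,
\begin{equation}\label{eq:boot}
\|du\|_{\cS_\om}\le C_0\|du(0)\|_{\cH_\om}+C_0\|du\|_\cS\|du\|_{\cS_\om}.
\end{equation}
\end{lemma}

\begin{proof}
Write $x=\|du\|_\cS\le1$ and $x_\om=\|du\|_{\cS_\om}$. Take $P$ and $A$ from Proposition~\ref{pr:gauge}. By \eqref{eq:A1}, \eqref{eq:P} and Lemma~\ref{la:prod},
\begin{equation}\label{eq:Pmult}
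\|Pf\|_{Y_\om}+\|P^Tf\|_{Y_\om}\lesssim\|f\|_{Y_\om}+x_\om\|f\|_Y
\end{equation}
for $Y=\cS$, for $Y=\cN$, and for $Y=\cH$ at any fixed time. Hence $\Psi_\alpha:=P\pa_\alpha u$ satisfies
\[
\|\Psi\|_{\cS_\om}\lesssim x_\om,\qquad\|\Psi\|_\cS\lesssim x,\qquad\|\Psi(0)\|_{\cH_\om}\lesssim\|du(0)\|_{\cH_\om}+x\,x_\om .
\]
Using $\pa_\alpha P=A_\alpha P-P\pa_\alpha B$ and \eqref{eq:wave}, we obtain
\begin{align*}
Z&=A_0\Psi_0-\sum_aA_a\Psi_a+P(R\cdot du+F),\\
Z_{\alpha\beta}&=A_\alpha\Psi_\beta-A_\beta\Psi_\alpha+P(R_\alpha\pa_\beta u-R_\beta\pa_\alpha u-G_{\alpha\beta}).
\end{align*}
By \eqref{eq:A}, \eqref{eq:A2} and \eqref{eq:Pmult},
\begin{equation}\label{eq:Z}
\|Z\|_{\cN_\om}+\|Z_{\alpha\beta}\|_{\cN_\om}\lesssim x\,x_\om .
\end{equation}
Lemma~\ref{la:divcurl} now gives $\|\Psi\|_{\cS_\om}\lesssim\|du(0)\|_{\cH_\om}+x\,x_\om$. Finally $du=P^T\Psi$, so \eqref{eq:Pmult} gives $x_\om\lesssim\|\Psi\|_{\cS_\om}+x\,x_\om$.
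\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{pr:lin} and \eqref{eq:emb}, on any $J=[t_0,t_1]\subset[0,T]$,
\begin{equation}\label{eq:short}
\|du\|_{\cS_\om(J)}\le C_1\|du(t_0)\|_{\cH_\om}+C_1\|(\pa_t-i\Lambda)du\|_{L^1(J;\cH_\om)}.
\end{equation}
Since $u$ is regular, all these norms are finite. Put $\eta=\min\{1,\frac1{2C_0}\}$. If $\|du\|_{\cS([0,T'])}\le\eta$, we can absorb the last term of \eqref{eq:boot} and obtain
\begin{equation}\label{eq:impr}
\|du\|_{\cS_\om([0,T'])}\le2C_0\|du(0)\|_{\cH_\om}.
\end{equation}

Choose $\delta>0$, depending on $u$, so that for $\om\equiv1$ the last term of \eqref{eq:short} is at most $\eta/2$ whenever $|J|\le\delta$. For small $\eps$ this gives $\|du\|_{\cS([0,\min\{\delta,T\}])}\le\eta$. Suppose that $\|du\|_{\cS([0,t_0])}\le\eta$, and let $t_1=\min\{t_0+\delta,T\}$. By \eqref{eq:impr}, \eqref{eq:short} and \eqref{eq:Sctrl},
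\[
\|du\|_{\cS([0,t_1])}\le2C_0(1+C_1)\|du(0)\|_\cH+\frac\eta2\le\eta,
\]
provided $\eps$ is small in terms of $C_0$ and $C_1$. After finitely many steps we reach $T$. Then \eqref{eq:impr} is \eqref{eq:mainw}, and \eqref{eq:main} follows from \eqref{eq:Sctrl}.
\end{proof}

\section{Wave maps and half-wave maps are admissible}\label{s:examples}

\subsection{Wave maps}

\begin{proposition}\label{pr:Omega}
Let $a_1,\dots,a_N\in C_c^\infty(\R^N;so(N))$, let $u$ be a regular map, and let $\Omega_\alpha=\sum_ja_j(u)\pa_\alpha u^j$. Then $\Omega=dB+R$, where $B$ is regular and $so(N)$-valued, and $B$ and $R$ satisfy the bounds in \eqref{eq:A1} and \eqref{eq:A2}. The constant depends only on $d$, $N$ and the $a_j$.
\end{proposition}

\begin{proof}
We suppress the sum over $j$ and write $c=a(u)$. Work on an interval on which $\|du\|_\cS\le1$. Lemma~\ref{la:moser} gives $\|\nabla c\|_{\cS_\om}\lesssim\|du\|_{\cS_\om}$. Since $dc=a'(u)du$, Lemmas~\ref{la:moser} and~\ref{la:prod} give $\|dc\|_\cS\lesssim\|du\|_\cS$. Define
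\[
B=\sum_kc_{\le k-3}\,u_k,\qquad R=\sum_k\big(c_k\,du_{\le k+2}-dc_{\le k-3}\,u_k\big).
\]
Then $B$ is $so(N)$-valued and $c\,du=dB+R$. If $q$ is the constant part of $u$, then
\[
B=a(q)(u-q)+\sum_k(c-a(q))_{\le k-3}u_k .
\]
This series converges absolutely in every $C^l(I;H^l)$, so $B$ is regular.

The $k$-th term of $dB$ has frequencies $|\xi|\approx2^k$. By \eqref{eq:low}, for $X\in\{\sE,\sW\}$,
\[
\|c_{\le k-3}\,du_k+dc_{\le k-3}\,u_k\|_X\lesssim\|du_k\|_X+2^k\|u_k\|_X\lesssim\|du_k\|_X .
\]
This proves \eqref{eq:A1}. Lemma~\ref{la:tri}, with $(b,g)=(c,du)$ and $(b,g)=(u,dc)$, gives $\|R_\alpha\pa_\beta u\|_{\cN_\om}\lesssim\|du\|_\cS^2\|du\|_{\cS_\om}$.
\end{proof}

Let $u$ take values in a closed submanifold $M\subset\R^N$. Let $\Pi(y)$ be the orthogonal projection onto $T_yM$, extended to a smooth, compactly supported, symmetric matrix function on $\R^N$. The commutator $\Omega_\alpha=[\pa_\alpha(\Pi(u)),\Pi(u)]$ is of the form treated in Proposition~\ref{pr:Omega}. Differentiating $\Pi(u)\pa_\beta u=\pa_\beta u$ gives
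\[
\Omega_\alpha\pa_\beta u=(\Id-\Pi(u))\pa_\alpha\pa_\beta u .
\]
Hence $G_{\alpha\beta}=0$, and the wave map equation is \eqref{eq:wave} with $F=0$. So regular wave maps into $M$ are covered by Theorem~\ref{th:main}. For $M=\Sph^2$,
\begin{equation}\label{eq:sphere}
\Omega_\alpha=\pa_\alpha u\,u^T-u\,\pa_\alpha u^T,\qquad\Omega\cdot du=u\big(|\nabla u|^2-|\pa_tu|^2\big).
\end{equation}

\subsection{Half-wave maps}

With $d\mu(h)=c_d|h|^{-d-1}dh$ we have $\Lambda f=-\mathrm{p.v.}\int\delta_hf\,d\mu$. Therefore
\[
\Lambda(fg)=f\Lambda g+g\Lambda f-\Gamma(f,g),\qquad\Gamma(f,g):=\int\delta_hf\,\delta_hg\,d\mu .
\]
Splitting the integral at $|h|=2^{-i}$ and $|h|=2^{-j}$, we find for $i\le j$ that
\begin{equation}\label{eq:kappa}
\kappa(i,j):=\int\min\{1,2^i|h|\}\min\{1,2^j|h|\}\,d\mu\lesssim2^i(1+j-i)\lesssim2^{\frac34i+\frac14j}.
\end{equation}

The following is the reduction of \cite{KS}, written so that every term of $F$ is visibly at least cubic.

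\begin{lemma}\label{la:KS}
A regular $\Sph^2$-valued map solving \eqref{eq:hwm} solves \eqref{eq:wave} with $\Omega$ as in \eqref{eq:sphere} and
\[
F=(\Id-uu^T)\rho\Lambda u-\Gamma(\rho,u)+\int\Big(\delta_hu\,(\delta_hu\cdot\tau_h\Lambda u)-\tfrac12|\delta_hu|^2\delta_h\Lambda u\Big)d\mu,
\]
where $\rho:=u\cdot\Lambda u=\frac12\int|\delta_hu|^2d\mu$.
\end{lemma}

\begin{proof}
The formula for $\rho$ follows from $u\cdot\delta_hu=-\frac12|\delta_hu|^2$. Differentiating \eqref{eq:hwm} in time gives
\[
\pa_{tt}u=(u\wedge\Lambda u)\wedge\Lambda u+u\wedge(u\wedge\Lambda^2u)-\int u\wedge(\delta_hu\wedge\delta_h\Lambda u)\,d\mu .
\]
Since $|\Lambda u|^2=|\pa_tu|^2+\rho^2$, the first term equals $(\Id-uu^T)\rho\Lambda u-u|\pa_tu|^2$. The second equals $\Delta u+u|\nabla u|^2$. The integrand equals
\[
\delta_hu\,(u\cdot\delta_h\Lambda u)+\tfrac12|\delta_hu|^2\delta_h\Lambda u,
\]
and $u\cdot\delta_h\Lambda u=\delta_h\rho-\delta_hu\cdot\tau_h\Lambda u$.
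\end{proof}

\begin{proposition}\label{pr:F}
If $\|du\|_\cS\le1$, then $\|F\|_{\cN_\om}\lesssim\|du\|_\cS^2\|du\|_{\cS_\om}$. Consequently $(\Omega,F)$ is $K$-admissible with $K=K(d)$.
\end{proposition}

\begin{proof}
The factor $\Id-uu^T$ is handled by Lemma~\ref{la:prod}. It remains to estimate
\[
T_\theta(a,b,c)=\int\delta_ha\,\delta_hb\;\tau_{\theta h}\Lambda c\,d\mu\quad(\theta=0,1),\qquad T_2(a,b,c)=\Gamma(\Gamma(a,b),c),
\]
where $a,b,c$ are components of $u$. Consider $T_\theta(a_i,b_j,c_k)$ for $\theta\in\{0,1,2\}$. By symmetry assume $i\le j$. Let $k_1\le k_2\le k_3$ be the increasing rearrangement of $i,j,k$.

If $f$ has frequencies $\lesssim2^l$, then $\delta_hf$ is the convolution of $f$ with a kernel of $L^1$ norm $\lesssim\min\{1,2^l|h|\}$. Also $\Lambda c_k$ is the convolution of $c_k$ with a kernel of $L^1$ norm $\lesssim2^k$. Hence $T_\theta(a_i,b_j,c_k)$ is an integral of products $\tau_{y_1}a_i\,\tau_{y_2}b_j\,\tau_{y_3}c_k$ against a measure in $(y_1,y_2,y_3)$. Its total mass is $\lesssim\kappa(i,j)2^k$ for $\theta=0,1$, and $\lesssim\kappa(i,j)\kappa(j,k)$ for $\theta=2$.

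In both cases the mass is
\begin{equation}\label{eq:mass}
\lesssim2^{\frac34k_1+\frac14k_2+k_3}.
\end{equation}
Indeed, by \eqref{eq:kappa} the first case needs $\frac34i+\frac14j+k\le\frac34k_1+\frac14k_2+k_3$. This holds in each of the three possible orderings. In the second case, if $k\ge j$ then $\kappa(j,k)\lesssim2^k$, and we are back in the first case. If $k\le j$, the mass is $\lesssim2^{\frac34(k_1+k_2)+\frac12k_3}$, which is smaller than \eqref{eq:mass}.

Put the two lower frequencies in $\sW$ and the highest in $\sE$. With $\beta_l=[\nabla u]_l$, \eqref{eq:holder} and \eqref{eq:b} give
\[
\|T_\theta(a_i,b_j,c_k)\|_\sN\lesssim2^{(k_1-k_2)/4}\beta_{k_1}\beta_{k_2}\;2^{-k_3\nu}\beta_{k_3}.
\]
The sum of all terms with a given $k_3$ has frequencies $\lesssim2^{k_3}$. By Young's inequality its $\sN$ norm is $\lesssim\|du\|_\cS^2\,2^{-k_3\nu}\beta_{k_3}$. Lemma~\ref{la:sum} now gives the bound for $F$. Admissibility follows from Proposition~\ref{pr:Omega} and $G_{\alpha\beta}=0$.
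\end{proof}

\section{Well-posedness: Proof of Corollary~\ref{co:hwm}}\label{s:wp}

If $u$ solves the half-wave map equation, so does $-u(-t)$. We therefore consider only $t\ge0$.

\subsection{Local solutions and stability}

Let $m_0=\lfloor d/2\rfloor+2$.

\begin{lemma}\label{la:local}
Let $u_0:\R^d\to\Sph^2$ with $u_0-q\in H^\infty$. Then \eqref{eq:hwm} has a regular $\Sph^2$-valued solution on $[0,T]$, with $T\gtrsim(1+\|u_0-q\|_{H^{m_0}})^{-1}$. Every regular solution conserves $\|u-q\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $\Lambda_n$ have the symbol $\min\{|\xi|,n\}$, and write $u=q+v$. The equation $\pa_tv=u\wedge\Lambda_nv$ is an ODE in $H^m$ for each $m\ge m_0$, and it preserves $|u|=1$. For $z\in H^1$,
\[
\int z\cdot(u\wedge\Lambda_nz)=\frac12\int z\cdot\big(u\wedge\Lambda_nz-\Lambda_n(u\wedge z)\big).
\]
The symbol is $1$-Lipschitz, so this is $O(\||\xi|\hat v\|_{L^1}\|z\|_{L^2}^2)$. The same identity with $q$ in place of $u$ shows that $\int v\cdot(u\wedge\Lambda_nv)=\int v\cdot(q\wedge\Lambda_nv)=0$. This also holds for $\Lambda$, and gives the conservation law.

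Differentiate the equation $l$ times, $1\le l\le m$. The term in which all derivatives fall on $\Lambda_nv$ is handled by the identity above. The other terms have symbols bounded by $|\xi||\eta|^l+|\xi|^l|\eta|$. Hence, uniformly in $n$,
\[
\frac d{dt}\|v\|_{H^m}\lesssim_m\||\xi|\hat v\|_{L^1}\|v\|_{H^m}\lesssim\|v\|_{H^{m_0}}\|v\|_{H^m}.
\]
This bounds $v$ and $\pa_tv$ in every $H^m$ on an interval of the stated length. A subsequence converges locally uniformly, and weakly in each $H^m$. The limit solves \eqref{eq:hwm}, and the equation shows that it is regular.
\end{proof}

\begin{lemma}\label{la:stab}
Let $u,\tilde u$ be $\Sph^2$-valued solutions of the half-wave map equation on $I=[0,T]$, with $u-q$ and $\tilde u-q$ bounded by $M$ in $L^\infty(I;H^1)$. Put
\[
\gamma_k=2^k\big(\|u_k\|_{L^2(I;L^\infty)}^2+\|\tilde u_k\|_{L^2(I;L^\infty)}^2\big).
\]
Then $z=u-\tilde u$ satisfies, for every integer $n\ge1$,
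\[
\|z\|_{L^\infty(I;L^2)}^2\le\big(\|z(0)\|_{L^2}^2+C2^{-n}TM^2\big)\exp\Big(CT+C\sum_{k\ge1}\min\{1,2^{\frac{n-k}2}\}\gamma_k\Big).
\]
\end{lemma}

\begin{proof}
Let $m=\frac12(u+\tilde u)$. Then $m\cdot z=0$ and $|m|^2=1-\frac14|z|^2$. Moreover $\pa_tz=m\wedge\Lambda z+z\wedge\Lambda m$ lies in $L^\infty_tL^2_x$. Hence
\begin{gather*}
\frac d{dt}\|z\|_{L^2}^2=2\int(z\wedge m)\cdot\Lambda z=\iint\delta_h(z\wedge m)\cdot\delta_hz\,d\mu\,dx=\iint D\,d\mu\,dx,\\
D:=\det(z,\delta_hm,\delta_hz).
\end{gather*}
Put $r=|z|+|\tau_hz|$. We claim that
\begin{equation}\label{eq:det}
|D|\lesssim r^2\big(|\delta_hu|^2+|\delta_h\tilde u|^2\big).
\end{equation}
This is clear where $|z|\ge1$. Where $|z|<1$ we have $|m|^2\ge\frac34$. Expand the determinant along the direction $m$. Since $m\cdot z=0$,
\[
|D|\lesssim|z|\big(|m\cdot\delta_hm||\delta_hz|+|\delta_hm||m\cdot\delta_hz|\big).
\]
Now use $|\delta_hz|\le r$ and the identities
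\[
2m\cdot\delta_hm=-|\delta_hm|^2-\tfrac14\delta_hz\cdot(z+\tau_hz),\qquad m\cdot\delta_hz=-\delta_hm\cdot\tau_hz .
\]
This proves \eqref{eq:det}.

For $|h|\le2^{-n}$ use $r\le4$ and $\|\delta_hu\|_{L^2}\le|h|M$, and likewise for $\tilde u$. We obtain
\[
\frac d{dt}\|z\|_{L^2}^2\lesssim2^{-n}M^2+\|z\|_{L^2}^2\int_{|h|>2^{-n}}\big(\|\delta_hu\|_{L^\infty}^2+\|\delta_h\tilde u\|_{L^\infty}^2\big)d\mu .
\]
Split $u=u_{\le0}+\sum_{1\le k\le n}u_k+\sum_{k>n}u_k$. The last integral, for $u$, is then bounded by a constant times
\[
1+\sum_{1\le j,k\le n}\kappa(j,k)\|u_j\|_{L^\infty}\|u_k\|_{L^\infty}+2^n\Big(\sum_{k>n}\|u_k\|_{L^\infty}\Big)^2 .
\]
By \eqref{eq:kappa} and Cauchy--Schwarz, this is
\[
\lesssim1+\sum_{k\ge1}\min\{1,2^{\frac{n-k}2}\}2^k\|u_k\|_{L^\infty}^2 .
\]
Gronwall's lemma completes the proof.
\end{proof}

\subsection{Global solutions}

\begin{proof}[Proof of Corollary~\ref{co:hwm}]
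\emph{Step 1: uniqueness.} If $u$ and $\tilde u$ satisfy \eqref{eq:class}, then $\sum_k\gamma_k/k<\infty$. By dominated convergence, the sum in Lemma~\ref{la:stab} is $o(n)$. If $z(0)=0$, letting $n\to\infty$ gives $z=0$. Regular solutions satisfy \eqref{eq:class}, so they are unique.

\emph{Step 2: smooth data.} Let $u_0-q\in H^\infty$, with $\|u_0\|_{\dot H^{d/2}}$ sufficiently small. By Lemma~\ref{la:prod}, $\|du(0)\|_{\cH_\om}\lesssim\|\nabla u_0\|_{\cH_\om}$. By Proposition~\ref{pr:F}, Theorem~\ref{th:main} applies on every compact interval of existence and gives
\begin{equation}\label{eq:glob}
\|du\|_{\cS_\om}\lesssim\|\nabla u_0\|_{\cH_\om}\qquad\text{for every weight }\om.
\end{equation}
The weight $\om_k=2^{(m_0-d/2)k}$ and the conservation law bound $\|u(t)-q\|_{H^{m_0}}$ uniformly. By Lemma~\ref{la:local} the solution is global, and \eqref{eq:glob} holds on $[0,\infty)$. Lemma~\ref{la:log} gives, for every $T$,
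\begin{equation}\label{eq:logb}
\sum_{k\ge1}\frac{2^k\|u_k\|_{L^2([0,T];L^\infty)}^2}{k+\log(2+T)}\lesssim\|u_0\|_{\dot H^{d/2}}^2 .
\end{equation}

\emph{Step 3: convergence of solutions.} Let $u^j$ be solutions with $u^j-q\in C([0,\infty);H^{d/2})$ that conserve $\|u^j-q\|_{L^2}$ and satisfy \eqref{eq:glob} and \eqref{eq:logb}. Assume that their data have $\dot H^{d/2}$ norm $O(\eps)$ and converge in $q+H^{d/2}$. We claim that $u^j-q$ is Cauchy in $C([0,T];H^{d/2})$.

By \eqref{eq:logb}, the exponent in Lemma~\ref{la:stab} is at most $C_T+C\eps^2n$. For small $\eps$ we conclude that, for all $n$,
\[
\|u^j-u^l\|_{L^\infty([0,T];L^2)}^2\le C_{T,M}\,2^{n/2}\big(\|u^j(0)-u^l(0)\|_{L^2}^2+2^{-n}\big).
\]
So the sequence is Cauchy in $C([0,T];L^2)$.

Since the data converge, there are integers $k_1<k_2<\cdots$ such that the frequencies $k\ge k_i$ contribute at most $4^{-i}$ to $\|\nabla u^j(0)\|_\cH$, for all $j$. Put $\om_k=1$ for $k<k_1$, and $\om_k=2^i$ for $k_i\le k<k_{i+1}$. This is a weight, $\om_k\to\infty$, and $\sup_j\|\nabla u^j(0)\|_{\cH_\om}<\infty$. By \eqref{eq:glob} the high frequencies of $u^j$ are small in $H^{d/2}$, uniformly in $j$ and $t$. The claim follows.

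\emph{Step 4: rough data.} Let $v^j=(u_0)_{\le j}$. Averaging $|v^j(x)-u_0(y)|$ over $|y-x|\le2^{-j}$ gives
\[
\big||v^j(x)|-1\big|\lesssim2^{-j}\|\nabla v^j\|_{L^\infty}+2^{jd/2}\|u_0-v^j\|_{L^2},
\]
which tends to $0$ because $u_0-q\in H^{d/2}$. Choose $\pi\in C_c^\infty(\R^3;\R^3)$ with $\pi(y)=y/|y|$ near $\Sph^2$. For large $j$, the map $u_0^j=\pi(v^j)$ is $\Sph^2$-valued and $u_0^j-q\in H^\infty$. Moreover $u^j_0-u_0\to0$ in $L^2$. By Lemma~\ref{la:moser},
\[
\|\nabla u_0^j\|_{\cH_\om}\lesssim\|\nabla u_0\|_{\cH_\om}\qquad\text{for every weight }\om.
\]
Taking a weight that tends to infinity and makes the right side finite, we see that $u^j_0-u_0\to0$ in $H^{d/2}$.

Let $u^j$ be the solutions from Step 2. By Step 3, $u^j-q$ converges in $C([0,T];H^{d/2})$ for every $T$, to a limit $u-q$. Then $u^j\wedge\Lambda u^j\to u\wedge\Lambda u$ in $C([0,T];L^2)$, so $u$ solves \eqref{eq:hwm}. It conserves $\|u-q\|_{L^2}$, and by Fatou's lemma it satisfies \eqref{eq:glob} and \eqref{eq:logb}. With \eqref{eq:Sctrl} and Step 1, this proves (a) and (b).

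To prove continuity, apply Step 3 to a convergent sequence of data interlaced with its limit. Smoothness follows from Steps 1 and 2. This proves (c).

\emph{Step 5: scattering.} In this step constants may depend on $u_0$. Let $p=\frac{2d}{d-2}$ and $e(t)=\sum_k\|u_k(t)\|_{L^p}$, and define $e^j$ in the same way for $u^j$. The terms of these series are $\lesssim\min\{2^k,2^{-k\nu}\}$, uniformly in $t$ and $j$. Hence $e^j(t)\to e(t)$.

By (a), each $u_k$ lies in $L^4(\R^d\times[0,\infty))$ and is Lipschitz in time with values in $L^4$. So $\|u_k(t)\|_{L^4}\to0$. Interpolation with $L^2$ and $L^\infty$ then shows that $e(t)\to0$ as $t\to\infty$.

Let $P^j$ be the gauge of $u^j$, and let $\phi^j$ be the function $\Psi_0-i\Theta$ in \eqref{eq:phi} for $\Psi=P^jdu^j$. Propositions~\ref{pr:gauge} and~\ref{pr:Omega}, with the formula for $B$, give $\|P^j(t)-\Id\|_{L^p}\lesssim e^j(t)$. Since $\dot H^\nu\subset L^d$,
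\[
\|\phi^j(t)-(\pa_t+i\Lambda)u^j(t)\|_{L^2}\lesssim\|P^j(t)-\Id\|_{L^p}\|du^j(t)\|_{L^d}\lesssim e^j(t).
\]
By \eqref{eq:phi} and \eqref{eq:Z}, $(\pa_t-i\Lambda)\phi^j$ is bounded in $\cN([0,T])$, uniformly in $j$ and $T$.

Fix $k$ and disjoint intervals $(s_l,t_l)$, $l=1,\dots,L$. Pairing $(\pa_t-i\Lambda)\phi_k^j$ with an $L$-step wave and using \eqref{eq:step}, we get
\[
\sum_l\|e^{-it_l\Lambda}\phi^j_k(t_l)-e^{-is_l\Lambda}\phi^j_k(s_l)\|_{L^2}\le C_k\sqrt{1+\log L}.
\]
Let $j\to\infty$. Then $\zeta_k(t)=e^{-it\Lambda}(\pa_t+i\Lambda)u_k(t)$ satisfies
\[
\sum_{l=1}^L\|\zeta_k(t_l)-\zeta_k(s_l)\|_{L^2}\le C_k\sqrt{1+\log L}+C\sum_{l=1}^L\big(e(s_l)+e(t_l)\big).
\]
Suppose $\zeta_k(t)$ has no limit in $L^2$. Then there is $\delta>0$ such that, for every $L$, we can choose the intervals with all increments at least $\delta$ and the last term at most $1$. This is impossible for large $L$. So each $\zeta_k$ converges. Finally $2^{k\nu}\sup_t\|\zeta_k(t)\|_{L^2}\lesssim[du]_k$ is square summable, and (d) follows by dominated convergence.
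\end{proof}

\appendix

\section{Product and composition estimates}\label{s:prod}

These are the usual paraproduct arguments, as in \cite{Mey}, carried out in the norms of Section~\ref{s:adm}.

\begin{lemma}\label{la:sum}
Let $X\in\{\sW,\sE,\sN,L^2_x\}$ and $0<\sigma\le d/2$. Suppose that $f=\mathrm{const}+\sum_kf^{(k)}$ with uniform convergence, and that $\|\nabla^lf^{(k)}\|_X\le2^{(l-\sigma)k}\gamma_k$ for $0\le l\le d+1$. Then
\[
\big\|\om_j2^{\sigma j}\|f_j\|_X\big\|_{\ell^2}\lesssim_\sigma\|\om_k\gamma_k\|_{\ell^2}.
\]
\end{lemma}

\begin{proof}
We have $\|\Delta_jf^{(k)}\|_X\lesssim\min\{1,2^{(d+1)(k-j)}\}2^{-\sigma k}\gamma_k$ and $\om_j\le\max\{1,4^{j-k}\}\om_k$. Since $\sigma>0$ and $\sigma+2<d+1$, Young's inequality applies.
\end{proof}

\begin{lemma}\label{la:prod}
Let $b$ be smooth and bounded with all its derivatives, and let $f$ be regular. For $Y\in\{\cS,\cN\}$,
\[
\|bf\|_{Y_\om}\lesssim\big(\|b\|_{L^\infty}+\|\nabla b\|_\cS\big)\|f\|_{Y_\om}+\|\nabla b\|_{\cS_\om}\|f\|_Y .
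\]
At a fixed time the same holds with both $Y$ and $\cS$ replaced by $\cH$.
\end{lemma}

\begin{proof}
We first show that, for $X\in\{\sE,\sN\}$,
\begin{equation}\label{eq:bern}
\|b_kf_j\|_X\lesssim2^{jd/2}\|b_k\|_\sE\|f_j\|_X .
\end{equation}
For $X=\sE$ this follows from $\|f_j\|_{L^\infty}\lesssim2^{jd/2}\|f_j\|_\sE$. For $X=\sN$, write $f_j=\psi*f_j$ with $\psi$ even, $\|\psi\|_{L^1}\lesssim1$ and $\|\psi\|_{L^\infty}\lesssim2^{jd}$. If $\|h\|_\sE\le1$, then by Cauchy--Schwarz
\[
\iint|f_jb_kh|\le\iint|f_j|\,\big(|\psi|*|b_kh|\big)\lesssim2^{jd/2}\|b_k\|_{L^\infty_tL^2_x}\iint|f_j|\,\tilde h,
\]
where $\tilde h=(|\psi|*|h|^2)^{1/2}$. For $\|g\|_\sW\le1$ we have
\[
\|g\tilde h\|_{L^2_{t,x}}^2=\int|\psi(y)|\,\|g\,\tau_yh\|_{L^2_{t,x}}^2\,dy\lesssim1 .
\]
So $\|\tilde h\|_\sE\lesssim1$, and \eqref{eq:bern} follows.

Now write $bf=\sum_k(b_{\le k+2}f_k+b_kf_{\le k-3})$, and let $\beta_k=[\nabla b]_k$. The $k$-th term has frequencies $\lesssim2^k$. Let $(X,Y)$ be $(\sE,\cS)$ or $(\sN,\cN)$. By \eqref{eq:bern} and \eqref{eq:b}, the $X$ norm of the $k$-th term is
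\[
\lesssim\|b\|_{L^\infty}\|f_k\|_X+2^{-kd/2}\beta_k\sum_{j\le k}2^j\,2^{j\nu}\|f_j\|_X
\lesssim\|b\|_{L^\infty}\|f_k\|_X+2^{-k\nu}\beta_k\|f\|_Y .
\]
Lemma~\ref{la:sum} with $\sigma=\nu$ gives the $\cN_\om$ estimate and the $\sE$ part of the $\cS_\om$ estimate. The fixed time estimate is the same argument with $X=L^2_x$.

It remains to treat the $\sW$ part. The terms $b_{\le k-3}f_k$ and $b_kf_{\le k-3}$ have frequencies $|\xi|\approx2^k$. By \eqref{eq:low} and \eqref{eq:b}, their $\sW$ norms are
\[
\lesssim2^{k/2}\big(\|b\|_{L^\infty}[f]_k+\beta_k\|f\|_\cS\big),
\]
which suffices. The other terms are $b_lf_k$ with $|l-k|\le2$. They contribute to $\Delta_j(bf)$ only if $j\le k+5$. By \eqref{eq:emb}, Bernstein's inequality and \eqref{eq:holder},
\[
2^{-j/2}\|\Delta_j(b_lf_k)\|_\sW\lesssim2^{j(d-1)/2}\|b_l\|_\sW\|f_k\|_\sE\lesssim2^{(j-k)(d-1)/2}\beta_l[f]_k .
\]
Since $\om_j\lesssim\om_k$ here, Young's inequality completes the proof.
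\end{proof}

\begin{lemma}\label{la:tri}
Let $b$ be a regular map, let $f,g$ be regular, and let $|i|\le3$. Suppose that $\|\nabla^l\mu^k\|_{L^\infty}\lesssim2^{lk}$ for $0\le l\le d+1$. Then
\[
\Big\|\sum_k\mu^k\,b_k\,g_{\le k+i}\,f\Big\|_{\cN_\om}\lesssim\|g\|_\cS\big(\|\nabla b\|_{\cS_\om}\|f\|_\cS+\|\nabla b\|_\cS\|f\|_{\cS_\om}\big).
\]
\end{lemma}

\begin{proof}
The sum equals $\sum_k(V^k+\tilde V^k)$, where
\[
V^k=\mu^kb_kg_{\le k+i}f_{\le k},\qquad\tilde V^k=\sum_{j<k}\mu^jb_jg_{\le j+i}f_k .
\]
Each derivative of $V^k$ or $\tilde V^k$ costs at most a factor $C2^k$. By \eqref{eq:holder}, \eqref{eq:low} and \eqref{eq:b}, for $l\le d+1$,
\begin{align*}
2^{-lk}\|\nabla^lV^k\|_\sN&\lesssim\|b_k\|_\sE\|g_{\le k+i}\|_\sW\|f_{\le k}\|_\sW\lesssim2^{-k\nu}[\nabla b]_k\|g\|_\cS\|f\|_\cS,\\
2^{-lk}\|\nabla^l\tilde V^k\|_\sN&\lesssim\sum_{j<k}\|b_j\|_\sW\|g_{\le j+i}\|_\sW\|f_k\|_\sE\lesssim2^{-k\nu}[f]_k\sum_j[\nabla b]_j[g]^*_{j+i}.
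\end{align*}
The last sum is $\lesssim\|\nabla b\|_\cS\|g\|_\cS$. Now apply Lemma~\ref{la:sum} with $\sigma=\nu$.
\end{proof}

\begin{lemma}\label{la:moser}
Let $\Phi\in C_c^\infty(\R^N)$, and let $u$ be a regular map with $\|\nabla u\|_\cS\lesssim1$. Then $\|\nabla(\Phi(u))\|_{\cS_\om}\lesssim_\Phi\|\nabla u\|_{\cS_\om}$. At a fixed time the same holds with $\cS$ replaced by $\cH$.
\end{lemma}

\begin{proof}
By telescoping, $\Phi(u)=\mathrm{const}+\sum_k\mu^ku_k$ with
\[
\mu^k=\int_0^1\Phi'(u_{\le k-1}+\theta u_k)\,d\theta .
\]
The chain rule and \eqref{eq:low} give $\|\nabla^l\mu^k\|_{L^\infty}\lesssim2^{lk}$. Apply Lemma~\ref{la:sum} with $(X,\sigma)=(\sE,\frac d2)$, $(\sW,\frac12)$ or $(L^2_x,\frac d2)$.
\end{proof}

\section{A substitute for the endpoint Strichartz estimate}\label{s:strich}

We use two classical facts. The first is the dispersive estimate
\[
\|e^{it\Lambda}\Delta_0^2\|_{L^1\to L^\infty}\lesssim(1+|t|)^{-\frac{d-1}2}.
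\]
The second is Hilbert's inequality: if the set $J^-\subset\R$ lies to the left of $J^+$, and $h\ge0$, then
\begin{equation}\label{eq:hilbert}
\int_{J^+}\int_{J^-}\frac{h(t)h(s)}{t-s}\,ds\,dt\le\pi\|h\|_{L^2(J^+)}\|h\|_{L^2(J^-)}.
\end{equation}
The next estimate is also known \cite{KM,FK}; we recall its short proof.

\begin{lemma}\label{la:bil}
If $d=3$, then $\|e^{it\Lambda}\Delta_0f\cdot e^{it\Lambda}g\|_{L^2_{t,x}}\lesssim\|f\|_{L^2}\|g\|_{L^2}$.
\end{lemma}

\begin{proof}
By Plancherel and Cauchy--Schwarz, it suffices to bound
\[
\int_{|\eta|\le2}\delta(\tau-|\eta|-|\xi-\eta|)\,d\eta
\]
uniformly in $\tau$ and $\xi\ne0$. In the coordinates $r=|\eta|$, $s=|\xi-\eta|$ we have $d\eta=2\pi rs|\xi|^{-1}dr\,ds$, with $|r-s|\le|\xi|$. On $r+s=\tau$, the variable $r$ ranges over an interval of length at most $\min\{2,|\xi|\}$. There $rs\le2(2+|\xi|)$. So the integral is at most $32\pi$.
\end{proof}

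\begin{proposition}\label{pr:key}
For $d\ge3$ and $k\in\Z$,
\[
\|e^{it\Lambda}\Delta_kf\|_\sW\lesssim2^{k(d-1)/2}\|f\|_{L^2}.
\]
\end{proposition}

\begin{proof}
By scaling we may take $k=0$. Fix an $L$-step wave $w$ with intervals $I_1,\dots,I_L$, numbered from left to right. Let
\[
Sf=w\,e^{it\Lambda}\Delta_0f,\qquad S_n=1_{I_n}S .
\]
We must show that $\|S\|_{L^2_x\to L^2_{t,x}}^2\lesssim1+\log L$.

Let $H\in L^2_{t,x}$ have compact support in time, and put $h(t)=\|H(t)\|_{L^2_x}$. Then
\[
S_n^*H=\int_{I_n}\Delta_0e^{-it\Lambda}(\bar wH)(t)\,dt,\qquad\|(\bar wH)(t)\|_{L^1_x}\le h(t).
\]
The dispersive estimate gives
\begin{equation}\label{eq:TT}
|\langle S_n^*H,S_m^*H\rangle|\lesssim\int_{I_n}\int_{I_m}\frac{h(t)h(s)}{(1+|t-s|)^{(d-1)/2}}\,ds\,dt .
\end{equation}
For $d\ge4$ the kernel is integrable, and summing over $n,m$ finishes the proof.

Let $d=3$. On $I_n$ the function $w$ is a single free wave, so Lemma~\ref{la:bil} gives $\|S_n\|\lesssim1$. Hence
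\[
\sum_n\|S_n^*H\|_{L^2}^2\lesssim\sum_n\|h\|_{L^2(I_n)}^2\le\|h\|_{L^2}^2 .
\]
For the terms with $n\ne m$, add empty intervals so that the number of intervals is $2^p$, with $p\lesssim 1+\log L$. For each pair $n\ne m$ there is exactly one dyadic block of $\{1,\dots,2^p\}$ that contains $n$ and $m$ in different halves.

Given a block, let $J^-$ and $J^+$ be the unions of the intervals in its two halves. By \eqref{eq:TT} and \eqref{eq:hilbert}, the pairs belonging to this block contribute $\lesssim\|h\|_{L^2(J^-\cup J^+)}^2$. Blocks of the same size are disjoint, and there are $p$ sizes. Altogether $\|S^*H\|_{L^2}^2\lesssim(1+p)\|H\|_{L^2}^2$.
\end{proof}

\begin{proposition}\label{pr:lin}
If $\phi$ is regular on $I=[t_0,t_1]$, then
\[
\|\phi\|_{\cS_\om}\lesssim\|\phi(t_0)\|_{\cH_\om}+\|(\pa_t-i\Lambda)\phi\|_{\cN_\om}.
\]
\end{proposition}

\begin{proof}
Let $Q$ be a bounded Fourier multiplier with real symbol, and let $m$ be a measurable function such that
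\begin{equation}\label{eq:hom}
\|m\,e^{it\Lambda}Qf\|_{L^2(\R^d\times I)}\le C_*\|f\|_{L^2}\qquad\text{for all }f.
\end{equation}
We claim that for $F\in L^1(I;L^2)$,
\begin{equation}\label{eq:inhom}
\Big\|m\int_{t_0}^te^{i(t-s)\Lambda}QF(s)\,ds\Big\|_{L^2(\R^d\times I)}\lesssim C_*\|F\|_\sN .
\end{equation}
By monotone convergence we may assume that $m$ is bounded. Let $\|H\|_{L^2(\R^d\times I)}=1$. The pairing of the function in \eqref{eq:inhom} with $H$ equals
\[
\int_I\langle F(s),e^{is\Lambda}z(s)\rangle\,ds,\qquad z(s):=\int_s^{t_1}Qe^{-it\Lambda}(\bar mH)(t)\,dt .
\]
The dual of \eqref{eq:hom} gives $\|z(s)-z(s')\|_{L^2}\le C_*\|H\|_{L^2(\R^d\times[s,s'])}$.

Choose nested partitions of $I$ into $2^n$ intervals, each carrying mass $2^{-n}$ of $|H|^2$. On each interval of the $n$-th partition, let $z^n$ be the value of $z$ at the right endpoint. Then $z^0=0$ and $\|z-z^n\|_{L^\infty_tL^2_x}\le C_*2^{-n/2}$. So $e^{is\Lambda}(z^n-z^{n-1})$ is a $2^n$-step wave multiplied by $O(C_*2^{-n/2})$. By \eqref{eq:step}, the pairing is
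\[
\lesssim C_*\|F\|_\sN\sum_{n\ge1}2^{-n/2}\sqrt{1+n}.
\]
This proves \eqref{eq:inhom}.

Apply \eqref{eq:hom} and \eqref{eq:inhom} to Duhamel's formula for $\phi_k$, with two choices of $m$ and $Q$.
\begin{itemize}
\item Take $\|m\|_\sW\le1$ and $Q=\Id$. Then $C_*=1$.
\item Take $m=w/\sqrt{1+\log L}$ for an $L$-step wave $w$, and $Q=\Delta_{k-1}+\Delta_k+\Delta_{k+1}$. Then $C_*\lesssim2^{k(d-1)/2}$ by Proposition~\ref{pr:key}.
\end{itemize}
Taking suprema over $m$, we obtain
\[
\|\phi_k\|_\sE+2^{-k(d-1)/2}\|\phi_k\|_\sW\lesssim\|\phi_k(t_0)\|_{L^2}+\|(\pa_t-i\Lambda)\phi_k\|_\sN .
\]
Multiply by $\om_k2^{k\nu}$ and take the $\ell^2$ norm.
\end{proof}

On bounded time intervals, $\sW$ controls $L^2_tL^\infty_x$ up to a logarithm.

\begin{lemma}\label{la:log}
If $u$ is a regular map on $I=[0,T]$, then
\[
2^k\|u_k\|_{L^2(I;L^\infty)}^2\lesssim\log(2+2^kT)\,[du]_k^2 .
\]
\end{lemma}

\begin{proof}
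Split $I$ into $L=\lceil2^kT\rceil$ intervals $I_n$ of equal length $\ell\le2^{-k}$. Put
\[
G=\psi*\big(|u_k|+2^{-k}|\pa_tu_k|\big),\qquad\psi(y)=2^{kd}(1+2^k|y|)^{-d-1}.
\]
Then $\|G\|_\sW\lesssim2^{-k/2}[du]_k$, and $G(x,t)\approx G(x',t)$ for $|x-x'|\le2^{-k}$. Since $|u_k|\lesssim\psi*|u_k|$, the fundamental theorem of calculus gives
\[
\sup_{t\in I_n}|u_k(x,t)|\lesssim\ell^{-1}\int_{I_n}G(x,s)\,ds .
\]
Let $M_n=\sup_{\R^d\times I_n}|u_k|$, and choose $x_n$ at which the left side is at least $M_n/2$. Then $\ell M_n^2\lesssim\int_{I_n}G(x_n,s)^2ds$.

Pick $t_n\in I_n$. Let $f^n$ have $L^2$ norm one, with Fourier transform a positive multiple of $e^{-ix_n\cdot\xi}1_{\{|\xi|\le2^{k-1}\}}$. The step wave $w=\sum_n1_{I_n}e^{i(t-t_n)\Lambda}f^n$ satisfies $|w|\gtrsim2^{kd/2}$ for $t\in I_n$ and $|x-x_n|\le2^{-k}$, because the phase there is at most $1$ in absolute value. Hence
\[
\|u_k\|_{L^2(I;L^\infty)}^2\le\sum_n\ell M_n^2\lesssim\|Gw\|_{L^2_{t,x}}^2\le(1+\log L)\|G\|_\sW^2 .\qedhere
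\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Can} T. Candy, \emph{Multi-scale bilinear restriction estimates for general phases}, Math. Ann. 375 (2019).

\bibitem{CH} T. Candy and S. Herr, \emph{On the division problem for the wave maps equation}, arXiv:1807.02066.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{ERS} E. Eyeson, S. Reyes Farina and A. Schikorra, \emph{On uniqueness for half-wave maps in dimension $d\ge3$}, arXiv:2211.05652.

\bibitem{FK} D. Foschi and S. Klainerman, \emph{Bilinear space-time estimates for homogeneous wave equations}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem{GL} P. G\'erard and E. Lenzmann, \emph{The half-wave maps equation on $\mathbb T$: Global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

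\bibitem{KK} A. Kiesenhofer and J. Krieger, \emph{Small data global regularity for half-wave maps in $n=4$ dimensions}, arXiv:1904.12709.

\bibitem{KM} S. Klainerman and M. Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{KT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{Kri} J. Krieger, \emph{Global regularity of wave maps from $\R^{3+1}$ to $\mathbb H^2$}, arXiv:math/0203143.

\bibitem{KS} J. Krieger and Y. Sire, \emph{Small data global regularity for half-wave maps}, Anal. PDE 11 (2018), 661--682.

\bibitem{Liu} Y. Liu, \emph{Global well-posedness for half-wave maps with $S^2$ and $\mathbb H^2$ targets for small smooth initial data}, arXiv:2109.13657.

\bibitem{Mar} K. Marsden, \emph{Global solutions to the 3D half-wave maps equation with angular regularity}, arXiv:2403.14567.

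\bibitem{Mey} Y. Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M. Bony}, Rend. Circ. Mat. Palermo (2), Suppl. 1 (1981).

\bibitem{MS} S. J. Montgomery-Smith, \emph{Time decay for the bounded mean oscillation of solutions of the Schr\"odinger and wave equations}, Duke Math. J. 91 (1998).

\bibitem{NSU} A. Nahmod, A. Stefanov and K. Uhlenbeck, \emph{On the well-posedness of the wave map problem in high dimensions}, Comm. Anal. Geom. 11 (2003).

\bibitem{RS} S. Reyes Farina and A. Schikorra, \emph{On wave systems with antisymmetric potential in dimension $d\ge4$ and well-posedness for (half-)wave maps}, arXiv:2404.19421.

\bibitem{Riv} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007).

\bibitem{SS} J. Shatah and M. Struwe, \emph{The Cauchy problem for wave maps}, Int. Math. Res. Not. (2002).

\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. 298 (2010).

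\bibitem{TT} F. Tang and S.-F. Tian, \emph{Sharp well-posedness and soliton resolution for the half-wave maps equation in $H^{1/2}_\bullet$}, arXiv:2610.36676.

\bibitem{Tao1} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001), 299--328.

\bibitem{Tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{Tat} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).

\end{thebibliography}

\end{document}
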